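# Beyond Rogers' bound in Hadwiger's covering problem, and the sharp entropic Rogers–Shephard inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every centrally symmetric convex body in $\mathbb R^n$ can be covered by $16\,n\,2^n$ smaller homothets, and every convex body by $O(2^n n\log\log n)$ smaller homothets. In both cases the best previous bound had order $2^n n\log n$; for symmetric bodies it goes back to Rogers (1957). We also prove the sharp inequality $h(X-Y)\le h(X)+n\log 2$ for i.i.d. log-concave random vectors in $\mathbb R^n$, conjectured by Madiman and Kontoyiannis.

## 1. Introduction

The Rogers–Shephard inequality $|K-K|\le\binom{2n}{n}|K|$ [RS1] and its relatives [RS2] were extended to log-concave functions in [AAGJV]. We treat two problems from this circle of ideas: Hadwiger's covering problem, where the inequality gave the best general bound for sixty years, and the sharp form of the inequality for entropy.

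### Hadwiger's problem

For a convex body $K\subset\mathbb R^n$, let $H(K)$ be the least number of sets $z+rK$, $0<r<1$, that cover $K$. Hadwiger [H] conjectured that $H(K)\le 2^n$.

For symmetric $K$, Rogers' covering theorem [R] gives (see [RZ])
$$H(K)\le 2^n\,(n\log n+n\log\log n+O(n)).\tag{1}$$
For general $K$ the same argument has $\binom{2n}{n}$ in place of $2^n$. This was improved by Huang, Slomka, Tkocz and Vritsiou [HSTV], and then to $(4-c)^n$ by Campos, van Hintum, Morris and Tiba [CHMT] together with the slicing theorem [KL]. In September 2026, Gorodzha [G] proved that the fractional illumination number is at most $2^n$, and obtained (1) for all convex bodies. To our knowledge, the order in (1) has not been improved, even for symmetric bodies.

**Theorem 1.** *Every centrally symmetric convex body $K\subset\mathbb R^n$ satisfies*
$$H(K)\le 16\,n\,2^n .$$

**Theorem 2.** *There is an absolute constant $C$ such that every convex body $K\subset\mathbb R^n$, $n\ge3$, satisfies*
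$$H(K)\le C\,2^n\,n\log\log n .$$

In both theorems the homothety ratio can be taken to be $1-\frac1{12n}$. Hadwiger's conjecture itself is not settled here.

The classical proof of (1) uses $H(K)\le2^n\vartheta(K)$, where $\vartheta$ is the translative covering density. For the ball, $\vartheta\ge cn$ [CFR]. So Theorem 1 matches, up to a constant, the best that any general bound on $\vartheta$ could give. We do not use coverings of space, for which the standard random construction cannot go below density $(\frac12+o(1))n\log n$ [BGLPS].

The factor $n\log n$ in (1) is the logarithm of the size of a $\frac1n$-net of $K$. We sort the net points by the volumes of their Macbeath regions. Points with small regions are few (Section 3), and points with large regions are cheaper to cover. For symmetric bodies the second fact follows from Brunn–Minkowski (Section 4). In general it requires a new self-similarity argument (Sections 5 and 6).

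### The entropic Rogers–Shephard inequality

Let $h$ denote differential entropy, and let $X,Y$ be i.i.d. with a log-concave density on $\mathbb R^n$. Madiman and Kontoyiannis [MK] proved $h(X-Y)\le h(X)+n\log4$ and conjectured that the sharp constant is $\log 2$. Melbourne and Tkocz [MT] proved the analogue for Rényi entropies of order at least $2$, and obtained $h(X-Y)\le h(X)+n$. The case $m=1$ of the next theorem is the conjectured inequality.

**Theorem 3.** *Let $X_0,\dots,X_m$ be i.i.d. with a log-concave density on $\mathbb R^n$. Then*
$$h(X_1-X_0,\dots,X_m-X_0)\le m\,h(X_0)+n\log(m+1).$$
*Equality holds when $X_0$ has independent one-sided exponential coordinates.*

The proof, in Section 7, is independent of the rest of the paper. We do not classify the equality cases.

## 2. Tools and setup

We write $|\cdot|$ for volume, $\kappa$ for the volume of the Euclidean unit ball of $\mathbb R^n$, $D^\circ$ for the polar of $D$, and $\|\cdot\|_K$ for the gauge of $K$. The letters $c,C$ denote positive absolute constants. We use the following known results about a convex body $D\subset\mathbb R^n$.

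* **(F1)** If $0\in D$, then $|\mathrm{conv}(D\cup -D)|\le2^n|D|$ [RS2].
* **(F2)** If $D$ has centroid $0$, then $|D||D^\circ|\le\kappa^2$ (Blaschke–Santaló) and $|D\cap -D|\ge2^{-n}|D|$ [MP].
* **(F3)** If $D=-D$, then $|D||D^\circ|\ge\pi^n/n!\ge2^{-n}\kappa^2$ [Ku].
* **(F4)** Suppose that the uniform random vector $U$ in $D$ is isotropic, that is, it has mean $0$ and covariance $I$. Then $D$ lies in the ball of radius $n+1$ about $0$ [KLS]. Moreover, let $n\ge2$ and let $G$ be a standard Gaussian vector. Every nonnegative, convex, positively homogeneous function $N$ satisfies
$$\frac{c}{\log n}\,\mathbb E N(G)\le\mathbb E N(U)\le C\log n\;\mathbb E N(G).$$
The upper bound is due to Eldan and Lehec [EL] and the lower bound to Bizeul and Klartag, both combined with [Kl]; see [BK, §1.2].

Fact (F4) is needed only for Theorem 2.

In Sections 2–6, $K$ has centroid $0$, and
$$\varepsilon=\frac1{12n},\qquad \beta=1-6\varepsilon,\qquad \lambda=\frac{1+\beta}2=1-3\varepsilon,\qquad K_0=K\cap -K .$$
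For $x\in(1-\varepsilon)K$, define the centred Macbeath region and its normalized size by
$$M(x)=\{v:\ x\pm v\in K\},\qquad T(x)=\frac1\varepsilon\Big(\frac{|M(x)|}{|K|}\Big)^{1/n}.$$
Note that $K-x\supset\varepsilon K$ and $0<T(x)\le 12n$.

Fix a maximal set $A\subset(1-\varepsilon)K$ such that the sets $x+\frac\varepsilon2K_0$, $x\in A$, have disjoint interiors. Then $A$ is finite and $(1-\varepsilon)K\subset A+\varepsilon K_0$.

If $N$ translates of $\lambda K$ cover $A$, then $N$ translates of $(1-2\varepsilon)K$ cover $(1-\varepsilon)K$. After rescaling, $N$ translates of $(1-\varepsilon)K$ cover $K$. **It therefore suffices to cover $A$ by translates of $\lambda K$.** This setup is invariant under invertible linear maps.

## 3. Few net points have small Macbeath regions

The idea of counting Macbeath regions through polarity and volume products comes from Arya, da Fonseca and Mount [AFM]. We give a direct proof of the estimate we need.

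**Lemma 4.** *For every $T>0$,*
$$\#\{x\in A:\ T(x)\le T\}\le(640\,T^2)^n .$$

*Proof.* Normalize $|K|=1$, and let $A_T$ be the set in question. For $x\in A_T$ put $D=(K-x)^\circ$. Then $M(x)^\circ=\mathrm{conv}(D\cup-D)$, so (F1) and (F3) give
$$|D|\ge2^{-n}|M(x)^\circ|\ge\frac{\kappa^2}{(4\varepsilon T)^n}.\tag{2}$$
Let $b$ be the centroid of $D$, and set $\Theta_x=\frac12(D+b)$. Then
$$\Theta_x\subset D\subset\varepsilon^{-1}K^\circ,\qquad |\Theta_x|\ge\frac{\kappa^2}{(8\varepsilon T)^n}.\tag{3}$$

We bound the overlap of the sets $\Theta_x$. For $\theta\in\mathbb R^n$ consider the cap
$$\mathcal C(\theta)=\Big\{y\in K:\ \langle\theta,y\rangle\ge\max_K\langle\theta,\cdot\rangle-\tfrac32\Big\}.$$
Suppose that $\theta\in\Theta_x$. We make two claims.

*(i) $x+\frac\varepsilon2K_0\subset\mathcal C(\theta)$.* Since $\theta\in D$, we have $\langle\theta,x\rangle\ge\max_K\langle\theta,\cdot\rangle-1$. If $v\in\frac\varepsilon2K_0$, then $x+v\in K$. Also $-2v\in K-x$, so $\langle\theta,v\rangle\ge-\frac12$.

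*(ii) $|\mathcal C(\theta)|\le(20\varepsilon T)^n$.* For $y\in\mathcal C(\theta)$ and $\eta\in D$ we have $\langle\eta-\theta,y-x\rangle\le1+\frac32$. By convexity, $D-\theta\supset\frac12(D-b)$. Hence $\mathcal C(\theta)-x\subset5(D-b)^\circ$. By (F2) and (2), this set has volume at most $5^n\kappa^2/|D|\le(20\varepsilon T)^n$.

The sets $x+\frac\varepsilon2K_0$ have disjoint interiors, and by (F2) each has volume at least $(\varepsilon/4)^n$. By (i) and (ii), no $\theta$ lies in more than $(80T)^n$ of the sets $\Theta_x$, $x\in A_T$. Now (3) and $|K^\circ|\le\kappa^2$ give
$$\#A_T\cdot\frac{\kappa^2}{(8\varepsilon T)^n}\le(80T)^n\,\frac{\kappa^2}{\varepsilon^n}.\qquad\square$$

## 4. Proof of Theorem 1

Let $K=-K$ and $x\in A$. For $v\in M(x)$ and $u\in\beta K$, the point $z=\frac12(x+v+u)$ lies in $K$, and
$$x-z=\tfrac12\big((x-v)-u\big)\in\tfrac12(K+\beta K)=\lambda K .$$
Let $Z$ be uniform in $K$. The Brunn–Minkowski and Bernoulli inequalities give
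$$\mathbb P(x\in Z+\lambda K)\ge\frac{|M(x)+\beta K|}{2^n|K|}\ge2^{-n}\big(1+\varepsilon(T(x)-6)\big)^n\ge2^{-n}\,\frac{T(x)+6}{12}.$$

Take $16n2^n$ independent copies of $Z$. The point $x$ is missed by all the corresponding translates with probability at most $\exp(-\frac43n(T(x)+6))$. Group the points of $A$ according to the integer $j\ge1$ with $j-1<T(x)\le j$. By Lemma 4, the expected number of missed points is at most
$$\sum_{j\ge1}a_j^{\,n},\qquad a_j=640\,j^2e^{-4(j+5)/3}.$$
With $r=e^{-4/3}$,
$$\sum_{j\ge1}a_j=640\,e^{-20/3}\,\frac{r(1+r)}{(1-r)^3}<0.7 .$$
Thus $\sum_j a_j^{\,n}<1$, and some choice of translates covers $A$. $\square$

## 5. Measures that are hard to cover

Now $K$ is arbitrary. Call a probability measure $\nu$ on $A$ **$L$-spread** if
$$\nu(z+\lambda K)\le L\,2^{-n}\qquad\text{for all }z\in\mathbb R^n .$$
Such measures are the obstruction to greedy covering.

Gorodzha [G] passes from differences to sums by an overlap-energy argument. The next lemma extends that argument by smearing each point over its own Macbeath region.

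**Lemma 5.** *Let $\nu$ be $L$-spread, and let $p$ be a bounded probability density vanishing outside $\beta K$. For each $x\in A$, let $\mu_x$ be an even probability measure on $M(x)$, and put $\rho=\sum_x\nu(x)\,\delta_x*\mu_x$. Then*
$$\|\rho*p\|_{L^2}^2\le L2^{-n}\sum_x\nu(x)\|\mu_x*p\|_{L^2}^2 .$$

*Proof.* The reflection of $\rho$ is $\check\rho=\sum_x\nu(x)\,\delta_{-x}*\mu_x$. The Fourier transforms of $\rho$ and $\check\rho$ are complex conjugates, so $\|\rho*p\|_{L^2}=\|\check\rho*p\|_{L^2}$. Now
$$(\check\rho*p)(z)=\sum_x\nu(x)\,(\mu_x*p)(z+x).$$
The term indexed by $x$ vanishes unless $z+x=v+u$ with $v\in M(x)$ and $u\in\beta K$. In that case $x+\frac z2=\frac12(x+v+u)\in\lambda K$. So the indices of the nonzero terms have total $\nu$-mass at most $L2^{-n}$. Apply Cauchy–Schwarz and integrate in $z$. $\square$

We will measure translations in the norm of the normalized polar projection body. Let $S_K$ be the surface area measure of $K$, put $\sigma=S_K/(2|K|)$, and define
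$$\|v\|_\Pi=\int_{S^{n-1}}|\langle v,\theta\rangle|\,d\sigma(\theta)=\frac{\|v\|_2\,\mathrm{vol}_{n-1}(P_{v^\perp}K)}{|K|}.$$
The normalized covariogram $g(v)=|K\cap(K+v)|/|K|$ satisfies
$$1-\|v\|_\Pi\le g(v)\le e^{-\|v\|_\Pi}.\tag{4}$$
Indeed, a chord of $K$ of length $a$ parallel to $v$ contributes length $(a-\|v\|_2)_+$ to $K\cap(K+v)$. This gives the lower bound, and shows that $t\mapsto g(tv)$ has right derivative $-\|v\|_\Pi$ at $0$. The upper bound follows because $g$ is log-concave.

Put $q=\beta/(1+\beta)\in[\frac13,\frac12]$. Given $\nu$, let $X_1,X_2,\dots$ have law $\nu$ and let $U$ be uniform in $K$, all independent. Define random points of $K$ by
$$W_0=U,\qquad W_j=(1-q)X_j+qW_{j-1}=\frac{X_j+\beta W_{j-1}}{1+\beta}.$$

**Lemma 6.** *Let $\nu$ be $L$-spread. Then:*

(a) *$L>\frac12$.*

(b) *There is $x\in\operatorname{supp}\nu$ such that $\|v\|_\Pi\le2L$ for all $v\in M(x)$.*

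(c) *For every measurable $\varphi\ge0$ and every $j\ge 0$,*
$$\mathbb E\varphi(W_j)\le(2L)^{j/2}\big(\mathbb E\varphi(U)^2\big)^{1/2}.$$

*Proof.* We use
$$\Big(\frac{1+\beta}{2\beta}\Big)^n\le(1+6\varepsilon)^n\le e^{1/2}<2.\tag{5}$$
Let $p$ be the uniform density on $\beta K$. For any choice of the $\mu_x$, the function $\rho*p$ is a probability density supported in $(1+\beta)K$. By Cauchy–Schwarz and (5),
$$\|\rho*p\|_{L^2}^2\ge\frac1{|(1+\beta)K|}>2^{-n-1}\|p\|_{L^2}^2 .$$
Lemma 5 therefore gives
$$\|p\|_{L^2}^2<2L\sum_x\nu(x)\|\mu_x*p\|_{L^2}^2.\tag{6}$$
Taking $\mu_x=\delta_0$ proves (a).

For (b), let $\mu$ be uniform on a segment $[-v,v]$. The difference of two independent uniform variables on $[-1,1]$ has density at most $\frac12$. Hence, by (4),
$$\|\mu*p\|_{L^2}^2\le\frac{\|p\|_{L^2}^2}2\int_{\mathbb R}g(tv/\beta)\,dt\le\frac{\|p\|_{L^2}^2}{\|v\|_\Pi}.$$
If every $x\in\operatorname{supp}\nu$ had some $v_x\in M(x)$ with $\|v_x\|_\Pi>2L$, then taking $\mu_x$ uniform on $[-v_x,v_x]$ would contradict (6).

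For (c), let $p_j$ be the density of $W_j$. Apply Lemma 5, with $\mu_x=\delta_0$, to the density of $\beta W_{j-1}$. By scaling and (5),
$$\|p_j\|_{L^2}^2\le(1+\beta)^n\,L2^{-n}\beta^{-n}\|p_{j-1}\|_{L^2}^2\le2L\|p_{j-1}\|_{L^2}^2 .$$
Thus $\|p_j\|_{L^2}^2\le(2L)^j/|K|$, and (c) follows by Cauchy–Schwarz on $K$. $\square$

## 6. Proof of Theorem 2

Lemma 6(b) does not by itself make $T(x)$ small. For the Euclidean ball, the unit ball of $\|\cdot\|_\Pi$ has relative volume radius of order $n^{-1/2}$, and we need about $n^{-1}$. We now show that a body carrying a spread measure cannot behave like the ball in this respect, even along a subspace of dimension $n/\log n$.

Throughout this section $\ell=\log n$, the dimension $n$ exceeds a suitable absolute constant, and a linear map has been applied so that $U$ is isotropic.

**Proposition 7.** *Suppose that an $\ell$-spread measure exists. Then every orthogonal projection $P$ of rank at least $n/\ell$ satisfies*
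$$\int\|P\theta\|_2\,d\sigma(\theta)\ge n/\ell^{8}.$$

*Proof.* Construct $W_j$ from the given measure. We apply a slight linear expansion to $W_j$. For reasons of volume, this must usually push $W_j$ out of $K$. On the other hand, given $X_1,\dots,X_j$, the expansion is nearly a translation. That translation must therefore have large $\Pi$-norm.

Put $s=\ell^2/n$ and $R=I+sP$. Then
$$\det R\ge(1+s)^{n/\ell}\ge e^{\ell/2}.$$
Let $j$ be the least integer with $q^j\le\ell^{-5}$. Then $q^{-j}\le3\ell^5$ and $j=O(\log\ell)$. The set $R^{-1}(1+\frac1n)K$ has volume at most $e^{1-\ell/2}|K|$. Lemma 6(c) gives
$$\mathbb P\big(RW_j\in(1+\tfrac1n)K\big)\le\big((2\ell)^je^{1-\ell/2}\big)^{1/2}\le\tfrac14,\tag{7}$$
because $j\log(2\ell)=O((\log\ell)^2)$.

Next, apply both sides of (F4), with Jensen's inequality for $PG=\mathbb E[G\mid PG]$ in between:
$$\mathbb E\|PU\|_K\le C\ell\,\mathbb E\|PG\|_K\le C\ell\,\mathbb E\|G\|_K\le C'\ell^2\,\mathbb E\|U\|_K\le C'\ell^2 .$$
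By Markov's inequality,
$$\mathbb P(\|PU\|_K>\ell^3)\le\tfrac14.\tag{8}$$

Write $W_j=Y+q^jU$, where
$$Y=(1-q)\sum_{i=1}^jq^{j-i}X_i\in(1-q^j)K$$
is independent of $U$. With $w=sq^{-j}PY$, we have
$$RW_j=\big[Y+q^j(U+w)\big]+sq^jPU .$$
If $U+w\in K$, the bracket lies in $K$. If $\|PU\|_K\le\ell^3$, the last term lies in $\frac1nK$. So (7) and (8) imply $\mathbb P(U+w\in K)\le\frac12$. Since $w$ is independent of $U$, the lower bound in (4) gives
$$\frac12\le\mathbb E\,(1-g(w))\le\mathbb E\|w\|_\Pi\le\frac{3\ell^7}{n}\,\mathbb E\|PX_1\|_\Pi.\tag{9}$$

Finally, for $a\in\mathbb R^n$, Jensen's inequality and Lemma 6(c) give
$$\mathbb E|\langle X_1,a\rangle|\le\mathbb E|\langle X_1+\beta U,a\rangle|\le2\,\mathbb E|\langle W_1,a\rangle|\le2\sqrt{2\ell}\,\|a\|_2 .$$
Take $a=P\theta$ and integrate against $\sigma$:
$$\mathbb E\|PX_1\|_\Pi\le2\sqrt{2\ell}\int\|P\theta\|_2\,d\sigma(\theta).$$
Together with (9), this proves the proposition for large $n$. $\square$

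**Corollary 8.** *No $\ell$-spread measure is supported on $\{x\in A:\ T(x)>\ell^{11}\}$.*

*Proof.* Suppose that there is one. By Lemma 6(b), some $x$ with $T(x)>\ell^{11}$ has $\|v\|_\Pi\le2\ell$ for all $v\in M(x)$. Let $V$ be uniform in $M(x)$, and let $S$ be the positive square root of its covariance matrix. The $L^1$ and $L^2$ norms of a log-concave random variable are equivalent, so
$$\int\|S\theta\|_2\,d\sigma(\theta)\le C\int\mathbb E|\langle V,\theta\rangle|\,d\sigma(\theta)=C\,\mathbb E\|V\|_\Pi\le2C\ell.\tag{10}$$

By (F4), $\mathbb E\|G\|_K\le C\ell$. Hence $2C\ell K$ has Gaussian measure at least $\frac12$, which gives $|K|^{1/n}\ge c/\ell$. Gaussians maximize entropy for a given covariance, so
$$\tau:=(\det S)^{1/n}\ge\frac{|M(x)|^{1/n}}{\sqrt{2\pi e}}\ge\frac{c\,T(x)}{n\ell}\ge\frac{c\,\ell^{10}}n\ge\frac1n .$$
The radius bound in (F4) shows that every eigenvalue of $S$ is at most $2n$, and hence at most $2n^2\tau$.

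Let $P$ project onto the span of the eigenvectors of $S$ with eigenvalue at least $e^{-6}\tau$, and let $d$ be its rank. Since $\tau$ is the geometric mean of the eigenvalues,
$$0\le d\log(2n^2)-6(n-d).$$
Thus $d\ge n/\ell$ for large $n$. But (10) gives
$$\int\|P\theta\|_2\,d\sigma(\theta)\le\frac{e^6}{\tau}\int\|S\theta\|_2\,d\sigma(\theta)\le\frac{C'n}{\ell^9},$$
contradicting Proposition 7. $\square$

*Proof of Theorem 2.* We use the standard greedy bound. Suppose that a nonempty set $B\subset A$ supports no $L$-spread measure. Then every nonempty subset of $B$ has more than a fraction $L2^{-n}$ of its points in one translate of $\lambda K$. Choosing such translates repeatedly covers $B$ with at most
$$1+L^{-1}2^n\log\#B$$
translates.

Split $A$ into $A_0=\{x:T(x)\le\ell^{11}\}$ and $A_1=\{x:T(x)>\ell^{11}\}$.

* By Lemma 4, $\log\#A_0\le n\log(640\,\ell^{22})$. By Lemma 6(a) we may take $L=\frac12$. So $A_0$ is covered by $O(2^nn\log\log n)$ translates.
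* By Lemma 4 with $T=12n$, $\log\#A_1\le Cn\ell$. By Corollary 8 we may take $L=\ell$. So $A_1$ is covered by $O(2^nn)$ translates.

This proves the theorem for large $n$. For the remaining dimensions $n\ge 3$, apply the greedy bound to $B=A$ with $L=\frac12$ and enlarge $C$. $\square$

## 7. Proof of Theorem 3

We use the transport form of the Brunn–Minkowski inequality, namely the displacement concavity of $e^{h/n}$ ([Mc]; see also [EKS]). If $\xi,\xi'$ have log-concave densities on $\mathbb R^n$ and are coupled optimally for the quadratic cost, then for $0<t<1$ the vector $t\xi+(1-t)\xi'$ has a density, and
$$e^{h(t\xi+(1-t)\xi')/n}\ge t\,e^{h(\xi)/n}+(1-t)\,e^{h(\xi')/n}.\tag{11}$$

Let $f=e^{-\psi}$ be the density of $X_0$, with $\psi$ convex. Put $h_0=h(X_0)=\mathbb E\psi(X_0)$ and $Z=(X_1-X_0,\dots,X_m-X_0)$. Log-concave vectors have finite entropy and finite second moments. The linear map $(X_0,\dots,X_m)\mapsto(X_0,Z)$ has determinant $1$, so
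$$h(Z)+h(X_0\mid Z)=(m+1)h_0.\tag{12}$$
Set $a=h_0-h(X_0\mid Z)$. We must show that $a\le n\log(m+1)$.

Given $Z=z$, the vector $X_0$ has a log-concave density proportional to $f(x)\prod_{i=1}^m f(x+z_i)$. Let $\eta(z)$ be its entropy, so that $\mathbb E\eta(Z)=h(X_0\mid Z)$.

Construct $X'$ so that, given $Z=z$, it has density $f$ and is optimally coupled with $X_0$. The optimal coupling is unique and depends measurably on $z$. Unconditionally, $X'$ also has density $f$. For $0<t<1$ define
$$Y_i=tX_i+(1-t)X',\qquad i=0,\dots,m .$$
Then $(Y_1-Y_0,\dots,Y_m-Y_0)=tZ$, and $Y_0$ has a conditional density given $Z$. So $(Y_0,\dots,Y_m)$ has a density.

Gibbs' inequality and the convexity of $\psi$ give
$$h(Y_0,\dots,Y_m)\le\sum_{i=0}^m\mathbb E\psi(Y_i)\le(m+1)h_0 .$$
In the other direction, apply (11) conditionally on $Z$, and then use (12):
$$\begin{aligned}
h(Y_0,\dots,Y_m)&=h(Z)+mn\log t+h(Y_0\mid Z)\\
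&\ge(m+1)h_0+mn\log t+n\,\mathbb E\log\big(t+(1-t)e^{(h_0-\eta(Z))/n}\big)\\
&\ge(m+1)h_0+mn\log t+n\log\big(t+(1-t)e^{a/n}\big).
\end{aligned}$$
The last step is Jensen's inequality for the convex function $y\mapsto\log(t+(1-t)e^y)$.

Comparing the two bounds gives
$$e^{a/n}\le\frac{t^{-m}-t}{1-t}.$$
Letting $t\uparrow1$ yields $e^{a/n}\le m+1$, as required.

Suppose finally that the coordinates of $X_0$ are independent standard exponentials. Given $Z$, the coordinates of $X_0$ are independent translates of exponentials of rate $m+1$. Hence $a=n\log(m+1)$, and equality holds. $\square$
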